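\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\sC}{{\mathcal C}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\L}{{\mathbb L}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\ch}{\operatorname{ch}}


\begin{document}

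\title{Algebraic cobordism of bundles on connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lee and Pandharipande write every double point cobordism class of
bundles as a linear combination of split bundles. We prove that one
term suffices. Over a nonsingular variety $X$, every class of
dimension at least $\dim X+3$ is represented by a single split bundle
on an irreducible variety with connected fibers over $X$. The bound is
optimal for every $X$ and every rank. In particular, in dimension at
least 3, the Riemann--Roch congruences are the only constraints on the
Chern invariants of a bundle on an irreducible variety. The rank 0
case answers, in these dimensions, Hirzebruch's question about the
Chern numbers of connected algebraic manifolds.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Pairs}
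We work with quasi-projective schemes over a field $k$ of
characteristic 0. Projective bundles parameterize lines. A bundle is
{\em split} if it is a direct sum of line bundles.

A {\em pair} over $X$ consists of a projective morphism $f:Y\to X$,
with $Y$ nonsingular of pure dimension $n$, and a bundle $E$ of rank
$r$ on $Y$. The group $\omega_{n,r}(X)$ of \cite{LeeP,LevP} is
generated by pairs, with disjoint union as addition, subject to the
double point relations
$$[W_\zeta,E]=[A,E]+[B,E]-[\P(\sO_D\oplus N),E]\ .$$
In such a relation, $E$ is a bundle on a nonsingular $(n+1)$-fold $W$
projective over $X\times\P^1$. The fiber $W_\zeta$ over
$\zeta\in\P^1(k)$ is nonsingular. The fiber over $0$ is the sum of two
nonsingular divisors $A$ and $B$ meeting transversely along $D$, and
$N$ is the normal bundle of $D$ in $A$. We write $\omega_*$ for
$\omega_{*,0}$.

\subsection{Linear combinations}
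For a partition $\lambda$ with at most $r$ parts, completed by zeros
to length $r$, let $\P^\lambda=\prod_i\P^{\lambda_i}$ and
$$\phi_\lambda=\Big[\P^\lambda,\ \bigoplus_{i=1}^r
\sO_{\P^{\lambda_i}}(1)\Big]\in\omega_{|\lambda|,r}(k)\ .$$
Let $\sC_{n,r}$ be the space of rational polynomials of degree $n$ in
the Chern classes of $T_Y$ and $E$. Their integrals are the {\em Chern
invariants} of $[Y,E]$. Lee and Pandharipande
\cite[Theorems 1--4]{LeeP} prove
\begin{equation}\label{basis}
\omega_{*,r}(X)=\omega_*(X)\otimes_{\omega_*(k)}\omega_{*,r}(k)\ ,
\qquad
\omega_{*,r}(k)=\bigoplus_\lambda\ \omega_*(k)\cdot\phi_\lambda\ ,
\end{equation}
where the second module is free, and that the Chern invariants give an
isomorphism
\begin{equation}\label{chern}
\omega_{n,r}(k)\otimes\Q\ \cong\ \sC_{n,r}^*\ .
\end{equation}

Thus every system of Chern invariants is attained by a rational linear
combination of split bundles. These results do not tell us which
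classes, or which invariants, belong to one bundle on one variety.

\subsection{Connected pairs}
Let $X$ be nonsingular and irreducible. A pair over $X$ is {\em
connected} if $Y$ is irreducible and all geometric fibers of $f$ are
nonempty and connected. Our main result removes the linear
combinations from the theorem of Lee and Pandharipande.

\begin{thm}\label{main}
Let $X$ be nonsingular and irreducible, and let $n,r\geq0$. If
$$n\geq\dim X+3\ ,$$
every element of $\omega_{n,r}(X)$ is the class of a single connected
pair $[Y\to X,E]$ with $E$ split. If $n<\dim X+3$, some element of
$\omega_{n,r}(X)$ is not the class of any connected pair.
\end{thm}

The statement is integral and includes the torsion classes of
$\omega_{n,r}(X)$. Since the basis elements are already connected,
the difficulty is to represent sums and negatives.

\subsection{Birational classes}
The Euler characteristic defines a homomorphism
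$$\chi:\omega_{n,r}(X)\to K_0(X)\ ,\qquad
[f:Y\to X,E]\mapsto\sum_i(-1)^i[R^if_*\sO_Y]\ ,$$
which ignores $E$ and is a birational invariant of $Y$ over $X$. We
obtain Theorem \ref{main} from two more precise results.

\begin{thm}\label{birat}
Let $X$ and $Y$ be nonsingular and irreducible, with
$\dim Y=n\geq\dim X+3$. Let $Y\to X$ be a projective morphism with a
rational section. A class $\alpha\in\omega_{n,r}(X)$ is represented by
a split bundle on an iterated blow-up of $Y$ along nonsingular centers
if and only if $\chi(\alpha)=\chi[Y\to X]$.
\end{thm}

For example, if $n\geq3$, every class in $\omega_{n,r}(k)$ with
$\chi=1$ is a split bundle on an iterated blow-up of $\P^n$.

\begin{thm}\label{euler}
Let $X$ be nonsingular and irreducible. Every element of $K_0(X)$
equals $\chi[Y\to X]$ for a projective morphism with a rational
section, where $Y$ is nonsingular and irreducible of dimension
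$\dim X+3$.
\end{thm}

Theorem \ref{euler} is proven in Section \ref{seuler}. Theorems
\ref{main} and \ref{birat} are proven in Section \ref{sglobal}, using
the local analysis of Section \ref{slocal}.

\subsection{Chern invariants}
An element $\alpha\in\sC_{n,r}^*$ satisfies the {\em Riemann--Roch
congruences} if $\alpha$ takes an integer value on the degree $n$ part
of $\td(T_Y)\ch(\sV)$ for every tensor product $\sV$ of exterior
powers of $T_Y$ and $E$. In Section \ref{schern}, we sharpen
\eqref{chern} as follows.

\begin{thm}\label{numbers}
Let $n\geq3$ and $r\geq0$. An element of $\sC_{n,r}^*$ is the system
of Chern invariants of a rank $r$ bundle on a geometrically
irreducible nonsingular projective $n$-fold if and only if it
satisfies the Riemann--Roch congruences.

For $k=\C$, the variety can be chosen simply connected. The bundle can
at the same time be chosen split or, if $r\geq1$, slope stable for
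some polarization.
\end{thm}

For instance, the Chern numbers $(c_1^3,c_1c_2,c_3)$ of connected
complex projective 3-folds are exactly the elements of
$2\Z\times24\Z\times2\Z$.

\subsection{Earlier work}
Milnor showed that every complex cobordism class of positive dimension
contains a nonsingular projective variety, possibly disconnected
\cite[Chapter VII]{Stong}. In 1958, Hirzebruch \cite{Hir} asked which
Chern numbers occur for connected varieties; see \cite{BV} for a
recent discussion. The case $r=0$ of Theorem \ref{numbers} answers the
question for $n\geq3$. We are not aware of an earlier solution.
Johnston \cite{J} studied the values of the single Chern number $s_n$
on connected varieties, and Geiges \cite{Ge} settled the almost
complex analog.

Adjusting Chern numbers by blowing up is an established idea. Halic
\cite{Hal} and Pasquotto \cite{Pa} use it for symplectic manifolds of
real dimensions 6 and 8, and Solomadin and Ustinovskiy \cite{SU} adjust
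$s_n$ by toric blow-ups over a point. Our local result, Proposition
\ref{local}, controls all Chern invariants at once. The twisting
relation which we use for bundles is from \cite{LeeP}.

The results of \cite{LeeP} were extended to principal bundles by
Preygel \cite{Pr} and to a bivariant setting by Annala and Yokura
\cite{AY}. These papers concern the structure of the cobordism groups.
We take \eqref{basis} and \eqref{chern} as input.

\subsection{Low dimensions}
For $n\leq\dim X+2$, we do not determine the classes of connected
pairs. The case $X=\Spec(\C)$, $r=0$ follows from known results.
Curves have $\chi\leq1$. Surfaces realize exactly the integers
satisfying
\begin{equation}\label{bmy}
c_1^2\leq\max(8\chi,9\chi)\ .
\end{equation}
Necessity follows from the classification of surfaces and the
Bogomolov--Miyaoka--Yau inequality \cite{BHPV}. For sufficiency, blow
up points on ruled surfaces and on \'etale covers of the
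Cartwright--Steger surface \cite{CS}.

\section{Blow-ups and twists}

\subsection{Background}\label{back}
We use resolution of singularities, weak factorization \cite{AKMW},
and the following results.

\begin{enumerate}
\item[(i)] The theory $\omega_*$ is the algebraic cobordism of Levine
and Morel \cite{LevP}, and $\omega_*(k)$ is the Lazard ring $\L$
\cite[Theorem 4.3.7]{LM}. The Milnor hypersurfaces
$H_{i,j}\subset\P^i\times\P^j$, $i\leq j$, generate $\L$. Let $s_i$ be
the Chern number given by the $i$th power sum of the Chern roots. Any
classes of dimensions $i=1,2,\ldots$ with $s_i\neq0$ are polynomial
generators of $\L\otimes\Q$ \cite[Chapter VII]{Stong}.

\item[(ii)] Choose a resolution $\widetilde Z$ of each irreducible
closed subvariety $Z$ of a scheme $S$. The classes
$[\widetilde Z\to S]$ generate $\omega_*(S)$ over $\L$
\cite[Theorem 4.4.7]{LM}.

\item[(iii)] Let $\L\to\Z[\beta]$ send $[Y]$ to
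$\chi(\sO_Y)\beta^{\dim Y}$. By \cite{DL},
$\omega_*\otimes_\L\Z[\beta]$ is connective $K$-theory. In particular,
if $S$ is nonsingular and $n\geq\dim S$, then $\chi$ identifies the
degree $n$ part of $\omega_*(S)\otimes_\L\Z[\beta]$ with $K_0(S)$.
\end{enumerate}

By (i) and \eqref{basis}, $\omega_{n,r}(k)$ is a lattice which is
unchanged by field extension. We denote it by $\omega_{n,r}$. Its
elements are determined by their Chern invariants.

\subsection{The kernel of $\chi$}
Let $I_{n,r}$ be the kernel of $\chi:\omega_{n,r}\to\Z$. For a scheme
$S$, let $I_{n,r}(S)$ be the degree $n$ part of
$$\omega_*(S)\cdot I_{*,r}\ \subset\ \omega_{*,r}(S)\ .$$
These subgroups are preserved by projective push-forward. Since
$\omega_{*,r}/I_{*,r}=\Z[\beta]$, we obtain from \eqref{basis} and
(iii) the following result.

\begin{lem}\label{kernel}
If $S$ is nonsingular and $n\geq\dim S$, then $I_{n,r}(S)$ is the
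kernel of $\chi:\omega_{n,r}(S)\to K_0(S)$. \qed
\end{lem}

\subsection{Moves}\label{moves}
We alter a pair $(Y,E)$ by two kinds of {\em moves}. Each has a
nonsingular closed center $C\subset Y$, with normal bundle $N$.

The first is to blow up $C$, of codimension at least 2, and pull back
$E$. By the double point relation for the degeneration to the normal
cone of $C$, the class of the pair changes by the push-forward of
\begin{equation}\label{blow}
[\P_{\P(N)}(\sO\oplus\sO(1)),E]-[\P(N\oplus\sO),E]\ \in\
\omega_{n,r}(C)\ .
\end{equation}

The second applies when $C$ is a divisor and $E=L\oplus E'$ near $C$.
We {\em twist}, replacing $L$ by $L(aC)$ for some $a\in\Z$. In the
same degeneration, twist $L$ by $a$ times the exceptional divisor. The
resulting relation shows that the class changes by the push-forward of
\begin{equation}\label{twist}
[\P(N\oplus\sO),(L\otimes N^a)\oplus E']-
[\P(N\oplus\sO),L(-a)\oplus E']\ .
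\end{equation}

We call \eqref{blow} or \eqref{twist} the {\em increment} of the move.
Increments lie in $I_{n,r}(C)$ by Lemma \ref{kernel}. The formulas make
sense without an ambient $Y$. If $C$ is projective, integration over
the projective bundles expresses the Chern invariants of an increment
as integrals over $C$ of universal polynomials in the Chern classes of
$T_C$, $N$, and $E$ (or $L$ and $E'$).

\subsection{Local modifications}\label{locmod}
Let $n\geq2$. A {\em local modification} is a finite sequence of moves
which starts from $(\A^n,\sO^{\oplus r})$, has all centers over the
origin, and twists only the $r$ given summands. Its {\em defect} is
the sum of its increments, pushed forward to $\Spec(k)$. Let
$$\Sigma_{n,r}\subset I_{n,r}$$
be the set of defects.

Blowing up commutes with flat base change, and completion does not
alter the fiber over the closed point. Hence a local modification can
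be carried out over any regular local ring with completion
$k[[x_1,\ldots,x_n]]$. The centers, their normal bundles, and the
restrictions of the summands to the centers remain the same. In
particular, we can carry it out at a rational point of any pair, after
trivializing the bundle near that point.

Every local modification has a rational point over the origin, where a
second one can be performed. So $\Sigma_{n,r}$ is a monoid.

\begin{prop}\label{local}
For $n\geq3$ and $r\geq0$, we have $\Sigma_{n,r}=I_{n,r}$.
\end{prop}

\section{Over a point}\label{slocal}

\subsection{Towers}
A {\em tower} is a variety obtained from $\Spec(k)$ by repeatedly
projectivizing split bundles. Towers are nonsingular projective toric
varieties. Products of towers, and invariant prime divisors of towers,
are again towers. The rank 0 case of the next Lemma is known, see
\cite{BR}.

\begin{lem}\label{towers}
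Split bundles on towers generate $\omega_{n,r}$.
\end{lem}

\begin{proof}
By \eqref{basis}, we need only show that towers span $\L$. We use
induction on the dimension and consider $H_{i,j}$ with $i\leq j$. The
case $j=1$ is clear. If $j\geq2$, then $H_{i,j}=\P(E)$ for a rank $j$
bundle $E$ on $\P^i$. Write $[\P^i,E]=\sum a_\lambda\phi_\lambda$. The
coefficients have dimension at most $i<\dim H_{i,j}$, so they lie in
the span of towers. Now apply the $\L$-linear map
$[Y,E]\mapsto[\P(E)]$.
\end{proof}

\begin{lem}\label{strata}
Let $V$ be a tower of dimension $n-c$, with $c\geq1$. There are line
bundles $N_1,\ldots,N_c$ on $V$ with the following property. For all
effective divisors $F_1,\ldots,F_c$ and all line bundles
$M_1,\ldots,M_r$ on $V$, some local modification contains $V$ over the
origin, with normal bundle $\bigoplus N_i(-F_i)$ and with the summands
of $E$ restricting to $M_1,\ldots,M_r$.
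\end{lem}

\begin{proof}
We use only toric moves. Call an invariant subvariety {\em interior}
if all invariant prime divisors which meet it lie over the origin. An
invariant subvariety of a later blow-up which maps into an interior
one is interior. Blowing up a fixed point $n$ times, and discarding
one of the original coordinate hyperplanes each time, produces an
interior fixed point.

Suppose $V=D_1\cap\cdots\cap D_c$ is interior, where the $D_i$ are
invariant prime divisors. Let $N_i=\sO_V(D_i)$. An invariant prime
divisor of $V$ has the form $G\cap V$ for an invariant prime divisor
$G$. Blow up $D_i\cap G$. The strict transform of $V$ is isomorphic to
$V$, the bundle $N_i$ becomes $N_i(-G)$, and the other $N_j$ are
unchanged. Every effective divisor on $V$ is linearly equivalent to an
effective invariant divisor, so we can reach $\bigoplus N_i(-F_i)$.
Twists along the divisors $G$ then produce the $M_i$.

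We must still show that every tower of dimension less than $n$ occurs
as an interior subvariety. Assume $V$ occurs, and let
$$V'=\P(L_1\oplus\cdots\oplus L_s)\to V\ ,\qquad 2\leq s\leq c\ .$$
Set $L_i=\sO$ for $i>s$. For a sufficiently ample $A$, the previous
paragraph lets us arrange $N_i=L_i\otimes A^{-1}$ for all $i$. The
exceptional divisor of the blow-up of $V$ then contains $V'$ as an
invariant subvariety.
\end{proof}

\subsection{Generation}

\begin{lem}\label{generate}
The monoid $\Sigma_{n,r}$ generates $I_{n,r}$ as a group.
\end{lem}

\begin{proof}
Let $\Gamma\subset I_{n,r}$ be the subgroup generated. In the
situation of Lemma \ref{strata}, the increment of a move with center
$V$ is a difference of two defects, and so lies in $\Gamma$. Write the
$F_i$ as sums of invariant prime divisors. By Section \ref{moves}, the
increment is a polynomial function of the multiplicities. If a
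polynomial takes values in $\Gamma$ at all nonnegative integer
arguments, finite differences show that it does so at all integer
arguments. Hence $\Gamma$ contains the increment of every move whose
center is a tower and whose bundles $N$ and $E$ are split.

Let $V$ now be a tower of dimension $n$ with a split bundle $E$.
Twists along invariant divisors give
$$[V,E]\equiv[V,\sO^r]\pmod\Gamma\ .$$
For trivial $E$, the increment \eqref{blow} of a projective center of
codimension $c$ depends linearly on $[C,N]\in\omega_{n-c,c}$. By Lemma
\ref{towers}, it lies in $\Gamma$ for all $C$ and $N$. Since $V$ is
rational, weak factorization gives $[V,\sO^r]\equiv[\P^n,\sO^r]$.

By Lemma \ref{towers} again, $\omega_{n,r}/\Gamma$ is generated by
$[\P^n,\sO^r]$. This class has $\chi=1$, so $\Gamma=I_{n,r}$.
\end{proof}

\subsection{Signs}
The hypothesis $n\geq3$ enters in the next result.

\begin{lem}\label{signs}
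Let $n\geq3$. A homomorphism $\psi:\omega_{n,r}\to\R$ which is
nonnegative on $\Sigma_{n,r}$ is a multiple of $\chi$.
\end{lem}

The proof occupies Sections \ref{reduce}--\ref{three}.

\subsubsection{Reduction to one line bundle}\label{reduce}
We may assume $\psi\neq0$. By \eqref{chern}, $\psi$ is the integral of
a unique real Chern polynomial. Let $j$ be its highest graded degree
in the Chern classes of $E$.

Suppose $j>0$. If a rank 1 local modification produces the line bundle
$M$, the same blow-ups with other twists produce
$\bigoplus M^{a_it}$, for any integers $a_i$ and $t$. The value of
$\psi$ on the defect is a polynomial in $t$ of degree at most $j$. The
coefficient of $t^j$ must be nonnegative. For suitable fixed $a_i$,
this coefficient is given by a nonzero Chern polynomial. We may
therefore assume, also when $j=0$, that $r=1$ and
$$\psi[Y,M]=\int_Yc_1(M)^j\,\Theta(T_Y)\ ,\qquad\Theta\neq0\ .$$
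We must exclude $j>0$ and prove $\psi\in\R\chi$ for $j=0$.

If $j$ is odd, reversing all twists changes the sign of $\psi$. Then
$\psi$ vanishes on $\Sigma_{n,1}$, and is a multiple of $\chi$ by
Lemma \ref{generate}. This contradicts \eqref{chern}. Hence $j$ is
even.

\subsubsection{Repeating a move}
Let $m=n-2$. Consider a nonsingular projective center $Z$ of dimension
$m$, with normal bundle $L\oplus\sO$, on which the line bundle of the
pair is $M$. Blow up $Z$ and twist by $a$ times the exceptional
divisor. Let $P_a(Z,L,M)$ be the value of $\psi$ on the sum of the two
increments. For each $a$, it is the integral of a polynomial $P_a$ in
the Chern classes of $T_Z$, $L$, and $M$. The value is the same if the
normal bundle is only an extension of $L$ by $\sO$.

Let $Z=H\times V$, where $H\subset\P^{i+1}$ is a nonsingular
hypersurface and $V$ is a tower. We allow $H$ to be a point of $\P^1$.
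We claim there is a line bundle $L_0$ on $Z$ for which
\begin{equation}\label{repeat}
P_a(Z,L_0(-F),M)\geq0
\end{equation}
for all effective divisors $F$ and all line bundles $M$ on $V$.

By Lemma \ref{strata}, some local modification contains the divisor
$D=\P^{i+1}\times V$, with normal bundle $N_1(-F)$ and line bundle
$M$. Choose a general pencil containing $H$, with base locus $B$, and
blow up $B\times V$. The strict transform of $D$ is fibered over
$\P^1$. The normal bundle in the $n$-fold of each nonsingular fiber is
an extension of $L_0(-F)$ by $\sO$, where
$$L_0=N_1\otimes\sO_{\P^{i+1}}(-\deg H)\ .$$
The fibers are disjoint and have the same Chern invariants, so we can
blow up and twist along any number $\nu$ of them. On the resulting
defect, $\psi$ equals a constant plus $\nu P_a(Z,L_0(-F),M)$. Letting
$\nu$ grow proves \eqref{repeat}.

\subsubsection{Dimension at least 4}
Let $n\geq4$. We first show $P_a=0$. If not, let $q$ be the total
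degree of $P_a$ in $c_1(L)$ and $c_1(M)$. In \eqref{repeat}, replace
$F$ by $tF$, take $M=\sO(utF)$, and let $t$ grow. For a suitable fixed
integer $u$, we obtain a nonzero Chern polynomial $\Xi$ of degree
$m-q$ with
$$\int_{H\times V}F^q\,\Xi(T_{H\times V})\geq0$$
for all $H$, all $V$, and all effective $F$.

If $q=m$, then $\Xi$ is a nonzero constant. But $F^m$ takes both
signs. It is $1$ for a hyperplane in $\P^m$. It is $-\binom m2$ for
$F=e+h$ on $\F_1\times\P^{m-2}$, where $e$ is the $(-1)$-curve of the
Hirzebruch surface and $h$ is the hyperplane class.

If $q<m$, take $V$ with a factor $\P^q$, and let $F$ be the hyperplane
class of that factor. We find that $\Xi$ is nonnegative on all
products $\P^\lambda$ and $H\times\P^\mu$ of dimension $m-q$. Choose
$\lambda$ of maximal length with $\Xi(\P^\lambda)\neq0$. Replace one
factor $\P^i$, $i\geq1$, by a quartic $H\subset\P^{i+1}$. Modulo
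decomposable classes,
$$[H]=\frac{s_i(H)}{s_i(\P^i)}\,[\P^i]
=\frac{4(i+2-4^i)}{i+1}\,[\P^i]\ .$$
The coefficient is negative. By maximality, the decomposable terms do
not contribute, so $\Xi$ changes sign. Both cases are impossible, and
$P_a=0$ for every $a$.

Suppose $j\geq2$. For arbitrary $Z$ and $M$, we have
$$0=P_a(Z,\sO,M)=\psi[Z\times\F_1,M(ae)]-\psi[Z\times\P^2,M]\ .$$
The coefficient of $a^2$ is $-\binom j2\int_Zc_1(M)^{j-2}\Theta(T_Z)$.
Taking $Z=\P^\lambda\times\P^{j-2}$ and $M=\sO_{\P^{j-2}}(1)$ shows
that $\Theta$ vanishes on every $\P^\lambda$, a contradiction.

Suppose $j=0$. For $i\geq2$, let $b_i\in\L$ be the increment of the
blow-up of $\P^{i-1}\times\P^1$ along $\P^{i-2}\times\{0\}$. Let $x$
and $y$ be the hyperplane classes and $e$ the exceptional class. The
blow-up replaces the stable Chern roots $x,y$ by $x-e,\,y-e,\,e$. We
have $ey=0$, $ex^{i-1}=0$, and $\int e^hx^{i-h}=-1$ for
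$2\leq h\leq i$. Therefore
$$s_i(b_i)=\int\big((x-e)^i+(y-e)^i+e^i-x^i-y^i\big)
=-i-(-1)^i\neq0\ ,$$
and $\L\otimes\Q=\Q[\P^1,b_2,b_3,\ldots]$. Each product $b_i\cdot[Y]$
is the increment of a center with normal bundle $\sO(1)\oplus\sO$.
Since $P_0=0$, both $\psi$ and $\chi$ vanish on every monomial of
dimension $n$ except $[\P^1]^n$. Hence $\psi\in\R\chi$.

\subsubsection{Dimension 3}\label{three}
Let $n=3$. If $j=2$, then $\psi$ is a nonzero multiple of
$\int c_1(M)^2c_1(T_Y)$. Take for $M$ the exceptional divisor of the
last blow-up. The integral is $-2$ if the center is a point, and
$2g-2$ if the center is a curve of genus $g$. The origin and a quartic
in the exceptional plane give opposite signs, so $j\neq2$.

Let $j=0$. Since $c_1c_2=24\chi$, we can use $(c_1^3,c_3)$ as
coordinates on $I_{3,0}\otimes\R$. The increment of a point is
$(-8,2)$. The increment of a curve $C$ of genus $g$ is
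$$\big(2g-2-2\,c_1(T_Y)\cdot C,\ 2-2g\big)\ .$$
A curve of degree $t$ in the exceptional plane has increment
$(t^2-7t,\,3t-t^2)$. Letting $t$ grow gives $\psi(1,-1)\geq0$. A
rational curve with normal bundle $\sO(-t)\oplus\sO$ has increment
$(2t-6,2)$, so $\psi(1,0)\geq0$ by \eqref{repeat}. Finally,
$$(-8,2)+2\,(1,-1)+6\,(1,0)=0\ .$$
Thus $\psi$ vanishes on all three vectors, and $\psi\in\R\chi$. The
proof of Lemma \ref{signs} is complete. \qed

\subsection{Proof of Proposition \ref{local}}
By Lemma \ref{signs}, the convex cone spanned by $\Sigma_{n,r}$ lies
in no half-space of $I_{n,r}\otimes\R$, and so is the whole space. Let
$\sigma\in\Sigma_{n,r}$. Then $-\sigma$ is a nonnegative combination
of linearly independent elements of $\Sigma_{n,r}$, necessarily with
rational coefficients. Hence $-\nu\sigma\in\Sigma_{n,r}$ for some
integer $\nu\geq1$, and
$$-\sigma=-\nu\sigma+(\nu-1)\sigma\in\Sigma_{n,r}\ .$$
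So $\Sigma_{n,r}$ is a group, equal to $I_{n,r}$ by Lemma
\ref{generate}. \qed

\section{Euler characteristics}\label{seuler}

\subsection{Double covers}
Singularities of the branch divisor change the Euler characteristic of
a double cover. However, imposing more singularities requires a
divisor of larger degree, which changes it as well. We will use a
$(\Z/2)^2$-cover in which the contributions of the degree cancel.

Let $\fb$ be a nonzero ideal on a nonsingular variety $Q$. Let
$\mu:Q'\to Q$ be a log resolution, with $\fb\,\sO_{Q'}=\sO(-G)$. We
write
$$\sJ(\fb)=\mu_*\sO\big(K_{Q'/Q}-\lfloor G/2\rfloor\big)$$
for the multiplier ideal of exponent $\frac12$. It is independent of
$\mu$ \cite[Chapter 9]{Laz}. For an effective divisor $\Delta$, let
$\sJ(\Delta)=\sJ(\sI_\Delta)$.

If $g:Y\to Q$ is a resolution of the double cover defined by a reduced
divisor $\Delta\in|\sL^2|$, then
\begin{equation}\label{double}
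g_*K_Y=K_Q\ \oplus\ \big(K_Q\otimes\sL\otimes\sJ(\Delta)\big)\ .
\end{equation}
Indeed, the normalized cover of $Q'$ is defined by
$\mu^*\sL(-\lfloor G/2\rfloor)$ and has rational singularities
\cite[Section 3]{EV}.

\subsection{Generators of $K_0(X)$}
Let $X$ be nonsingular and irreducible of dimension $d$, and let
$$p:P=X\times\P^1\times\P^1\to X$$
be the projection. Let $P_0$ and $P_\infty$ be the fibers of $P$ over
the points $0$ and $\infty$ of the first $\P^1$.

Let $Z\subset X$ be an irreducible closed subvariety of codimension
$c\geq0$. Let $z=(t,u)$ be a rational point of $\P^1\times\P^1$ with
$t\in\{0,\infty\}$. Define
$$\fa_{Z,z}=\sI_{Z\times z}^{\,2c+3}\ ,\qquad
\sF_{Z,z}=\sJ(\fa_{Z,z})\big/\sJ(\fa_{Z,z}\cdot\sI_{P_t})\ .$$
The sheaf $\sF_{Z,z}$ is supported on $Z\times z$. Near the generic
point of $Z\times z$, a single blow-up is a log resolution. The
exceptional divisor has discrepancy $c+1$, and its coefficient in
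$\lfloor G/2\rfloor$ is $c+1$ for the first ideal and $c+2$ for the
second. So $\sF_{Z,z}$ has generic length 1.

The class
$$\gamma_Z=p_*[\sF_{Z,z}]\in K_0(X)$$
is independent of $z$ by symmetry. It differs from $[\sO_Z]$ by
classes with smaller support. By induction on the dimension of the
support, the classes $\gamma_Z$ generate $K_0(X)$.

\subsection{The branch divisor}
Fix $\kappa\in K_0(X)$ and an ample line bundle $A$ on $X$. Since
$[A]-1$ is nilpotent, the classes $(\kappa+1)[A]^{-a}$, $a\in\Z$, span
a finitely generated group. They therefore all lie in the span of
finitely many classes $\gamma_{Z_1},\ldots,\gamma_{Z_s}$. Choose $a$
so that $A^{2a}\otimes\sI_{Z_i}^h$ is globally generated for all $i$
and all $0\leq h\leq2d+3$. Only then write
\begin{equation}\label{kappa}
(\kappa+1)[A]^{-a}=\sum_in_i\,\gamma_{Z_i}\ .
\end{equation}

For each $i$, choose $|n_i|$ points $z=(t,u)$, with $t=\infty$ if
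$n_i>0$ and $t=0$ if $n_i<0$. All these points are taken distinct. Let
$\fa$ be the product of the corresponding ideals $\fa_{Z_i,z}$ and the
ideal of $X\times z_1$, where $z_1=(1,0)$. The last factor will supply
the rational section.

The ideal $\fa$ is a finite sum of ideals $\sI_{Z_i}^h\cdot\fb$, with
$h\leq2d+3$ and $\fb$ an ideal on $\P^1\times\P^1$. To see this,
expand each factor of $\fa$ in powers of $\fm_z$, and multiply the
terms by high powers of the ideals $\fm_{z'}$ of the other chosen
points. Consequently, if
$$\sM=A^a\boxtimes\sO(m,m)$$
with $m$ large, then $\sM^2(-P_0)\otimes\fa$ is globally generated.
Let $B$ be the divisor of a general member of a finite dimensional
generating space of sections. Since $\fa$ vanishes only in codimension
at least 2, the divisors $B+P_0$ and $B+P_\infty$ are reduced. Both
belong to $|\sM^2|$.

On a log resolution of $\fa\cdot\sI_{P_0+P_\infty}$, the moving part
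of $B$ is nonsingular and transverse to the remaining divisors by
Bertini's theorem. It does not contribute to $\lfloor G/2\rfloor$.
Hence
$$\sJ(B+P_t)=\sJ(\fa\cdot\sI_{P_t})\ ,\qquad t=0,\infty\ .$$
Denote this ideal by $\sJ_t$. The quotient $\sJ(\fa)/\sJ_t$ is the
direct sum of the sheaves $\sF_{Z_i,z}$ at the chosen points over $t$.
Near $X\times z$, we have $K_{P/X}\otimes\sM\cong p^*A^a$. By
\eqref{kappa},
\begin{equation}\label{diff}
p_*[K_{P/X}\otimes\sM\otimes\sJ_0]-
p_*[K_{P/X}\otimes\sM\otimes\sJ_\infty]=\kappa+1\ .
\end{equation}

\subsection{Proof of Theorem \ref{euler}}
Let $Q=P\times\P^1$, and let $R\subset Q$ be the preimage of four
rational points of the new factor. Consider the double covers of $Q$
with the following branch divisors and line bundles:
$$\begin{array}{lll}
\Delta_1=P_0+P_\infty+R\ , &\quad& \sL_1=\sO(1,0,2)\ ,\\
\Delta_2=B+P_\infty\ , && \sL_2=\sM\boxtimes\sO\ ,\\
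\Delta_3=B+P_0+R\ , && \sL_3=\sM\boxtimes\sO(2)\ .
\end{array}$$
The normalized fiber product of the first two is a $(\Z/2)^2$-cover,
whose third intermediate cover has data $(\Delta_3,\sL_3)$. It is
irreducible because all three double covers are ramified. Let $Y$ be
an equivariant resolution which is an isomorphism over the nonsingular
locus, with maps $g:Y\to Q$ and $f:Y\to X$. The dimension of $Y$ is
$d+3$.

Let $x$ be one of the four points. At the generic point of
$X\times z_1\times x$, the divisors $\Delta_1$ and $\Delta_2$ are
nonsingular and transverse. The cover is nonsingular and totally
ramified there, so $f$ has a rational section.

By Grauert--Riemenschneider vanishing, $Rg_*K_Y=g_*K_Y$. Regularity of
a rational top form on a nonsingular variety can be tested after a
generically finite proper pull-back. Thus the eigensheaves of $g_*K_Y$
are computed on the intermediate covers, and \eqref{double} gives
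$$g_*K_Y=K_Q\ \oplus\ \bigoplus_{i=1}^3
K_Q\otimes\sL_i\otimes\sJ(\Delta_i)\ .$$
The ideal $\sJ(\Delta_1)$ is trivial. The ideals $\sJ(\Delta_2)$ and
$\sJ(\Delta_3)$ are the pull-backs of $\sJ_\infty$ and $\sJ_0$.

Tensor by $K_X^{-1}$ and push forward to $X$. The first summand
contributes $\chi(\sO(-2,-2,-2))=-1$, and the second contributes
$\chi(\sO(-1,-2,0))=0$. On the last $\P^1$, the other two summands
have degrees $-2$ and $0$. Together they contribute the left side of
\eqref{diff}. We conclude
$$f_*[K_{Y/X}]=\kappa\ .$$
By Grothendieck duality, $f_*[\sO_Y]=-\kappa^\vee$. Since $\kappa$ was
arbitrary, the Theorem follows. \qed

\section{Representatives over $X$}\label{sglobal}

\subsection{Generic fibers}
Let $S$ be reduced, and let $\eta$ be the generic point of an
irreducible component $Z$. In characteristic 0, passing to the fiber
over $\eta$ preserves nonsingularity and double point relations. We
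obtain a homomorphism
$$\omega_{n,r}(S)\to\omega_{n-\dim Z,r}(k(Z))=\omega_{n-\dim Z,r}\ ,
\qquad\epsilon\mapsto\epsilon_\eta\ .$$
By Section \ref{back}(ii), every $\epsilon\in I_{n,r}(S)$ is a finite
sum
\begin{equation}\label{degree}
\epsilon=\sum_{Z'\subset S}[\widetilde{Z'}\to S]\cdot a_{Z'}\ ,
\qquad a_{Z'}\in I_{*,r}\ ,
\end{equation}
and then $\epsilon_\eta=a_Z$. In particular,
$\epsilon_\eta\in I_{*,r}$. If $\epsilon_\eta=0$, then $\epsilon$ is
pushed forward from $I_{n,r}(S')$ for a closed subset $S'\subset S$
which does not contain $\eta$.

\subsection{Proof of Theorem \ref{birat}}
The condition on $\chi$ is necessary by birational invariance. For
sufficiency, we prove the following claim by Noetherian induction on
the reduced closed subscheme $S\subset X$.

\vspace{6pt}
\noindent{\em For every $Y\to X$ as in the Theorem, every split bundle
$E$ on $Y$, and every $\epsilon\in I_{n,r}(S)$, some sequence of moves
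preserving the splitting changes $[Y\to X,E]$ by the image of
$\epsilon$ in $\omega_{n,r}(X)$.}
\vspace{6pt}

By Lemma \ref{kernel}, the Theorem is the case $S=X$, $E=\sO^r$, and
$\epsilon=\alpha-[Y\to X,\sO^r]$. The claim is trivial for empty $S$.
Otherwise, let $Z$ be a component of $S$, with generic point $\eta$.

Since $\sO_{X,\eta}$ is regular, it is dominated by a valuation ring
of $k(X)$ with residue field $k(Z)$. Apply the valuative criterion to
the rational section. We find a point $y\in Y$ over $\eta$ with
residue field $k(Z)$. It is the only point of $\overline{\{y\}}$ over
$\eta$, and
$$\widehat\sO_{Y,y}\cong k(Z)[[x_1,\ldots,x_c]]\ ,\qquad
c=n-\dim Z\geq3\ .$$
Proposition \ref{local}, over the field $k(Z)$, provides a local
modification with defect $\epsilon_\eta$. By Section \ref{locmod}, we
can perform it over $\Spec(\sO_{Y,y})$, using the given summands of
$E$.

We extend the moves to $Y$ one at a time. The closure of the next
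center is nonsingular at all points over $y$. By embedded resolution,
it becomes nonsingular after auxiliary blow-ups whose centers lie over
$\overline{\{y\}}\setminus\{y\}$. We then perform the move along its
strict transform. The auxiliary blow-ups change nothing over
$\Spec(\sO_{Y,y})$, and their centers do not dominate $Z$.

All centers map into $Z$. The increments therefore sum to a class
$\delta\in I_{n,r}(S)$ with $\delta_\eta=\epsilon_\eta$. By
\eqref{degree}, $\epsilon-\delta$ comes from $I_{n,r}(S')$ for a
strictly smaller $S'$. Rational sections lift through blow-ups along
nonsingular centers, so the induction hypothesis applies to the new
pair and $S'$. \qed

\subsection{Proof of Theorem \ref{main}}
Let $d=\dim X$, let $n\geq d+3$, and let $\alpha\in\omega_{n,r}(X)$.
Apply Theorem \ref{euler} to $\chi(\alpha)$, take the product with
$\P^{n-d-3}$, and apply Theorem \ref{birat}. We obtain
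$\alpha=[Y\to X,E]$, where $Y$ is irreducible, $E$ is split, and
$Y\to X$ has a rational section. The generic fiber is connected and
has a rational point, so it is geometrically connected. Since $X$ is
normal, all geometric fibers are connected by Zariski's theorem.

If $n<d$, there are no connected pairs. If $n=d$ or $n=d+1$, the
generic fiber of a connected pair has $\chi\leq1$, which excludes
$2[X\times\P^{n-d}\to X,\sO^r]$. If $n=d+2$, the generic fiber of
$$\big(2[\P^2]-[\P^1\times\P^1]\big)\cdot[X\to X,\sO^r]$$
has $\chi=1$ and $c_1^2=10$, contrary to \eqref{bmy}. \qed

\vspace{6pt}
The last class is not represented by any irreducible $Y$, since the
components of the geometric generic fiber would be conjugate and their
number would divide $\chi=1$. So the bound is optimal even if we drop
the condition on the fibers.

\section{Chern invariants}\label{schern}

\subsection{Congruences}
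The Hattori--Stong theorem \cite{Hat,Stong} states that an element of
$\L\otimes\Q$ lies in $\L$ if and only if it satisfies the
Riemann--Roch congruences. The extension to bundles is formal.

\begin{lem}\label{hs}
Under \eqref{chern}, the lattice $\omega_{n,r}$ consists exactly of
the elements which satisfy the Riemann--Roch congruences.
\end{lem}

\begin{proof}
Elements of $\omega_{n,r}$ satisfy the congruences by
Hirzebruch--Riemann--Roch. Conversely, suppose they hold for
$$\alpha=\sum a_\mu\phi_\mu\ ,\qquad a_\mu\in\L\otimes\Q\ .$$
Choose $\lambda$ of maximal size with $a_\lambda\neq0$. Let $L_i$ be
the formal line bundle summands of $E$, and let $m_\lambda$ be the
monomial symmetric function in the classes $L_i-1$. It is an integral
polynomial in the exterior powers of $E$. On $\phi_\mu$ with
$|\mu|\leq|\lambda|$, the class $\ch(m_\lambda)$ is that of a point if
$\mu=\lambda$, and is zero otherwise.

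Let $\sV(T)$ be an integral polynomial in the exterior powers of the
tangent bundle. The congruence for $\sV(T)\otimes m_\lambda$ on
$\alpha$ is then the congruence for $\sV(T\oplus\sO^{|\lambda|})$ on
$a_\lambda$. The exterior powers of $T\oplus\sO^{|\lambda|}$ generate
the same ring as those of $T$, so $a_\lambda\in\L$. Subtract
$a_\lambda\phi_\lambda$ and repeat.
\end{proof}

\subsection{Stability}\label{stable}
Let $k=\C$. Let $H$ be ample on a nonsingular projective $n$-fold $Y$,
and let $\sigma:Y'\to Y$ be a sequence of blow-ups with nonsingular
centers over finitely many points. Choose an exceptional $\Q$-divisor
$F$ for which $A=\sigma^*H-F$ is ample. For $0<t\leq1$, the class
$H_t=\sigma^*H-tF$ is ample, and
$$H_t^{n-1}=(1-t^{n-1})\,\sigma^*H^{n-1}+t^{n-1}A^{n-1}\ .$$
Among the subsheaves of a fixed bundle $E'$ on $Y'$, the
$\sigma^*H$-slopes are discrete and the $A$-slopes are bounded above.
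Hence $E'$ is $H_t$-stable for small $t$ if
\begin{enumerate}
\item[(i)] $E'$ is $\sigma^*H$-semistable, and
\item[(ii)] every nonzero subsheaf of smaller rank and equal
$\sigma^*H$-slope has smaller $A$-slope.
\end{enumerate}

For an example in rank $r\geq1$, blow up $r+1$ points, with
exceptional divisors $e_0,\ldots,e_r$, and let $F$ be a multiple of
$\sum e_i$. Choose $r+1$ general linear forms on $\C^r$, and let $E'$
be the kernel of the map
$$\sO^r\to\bigoplus_{i=0}^r\sO_{e_i}$$
which they define. Then $E'$ is locally free and satisfies (i). A
subsheaf of rank $0<w<r$ and $\sigma^*H$-slope 0 lies in
$E'\cap(U\otimes\sO)$ for a $w$-dimensional subspace $U\subset\C^r$.
At least $w+1$ of the forms are nonzero on $U$. Since
$$-\frac{w+1}{w}<-\frac{r+1}{r}\ ,$$
condition (ii) holds as well.

\subsection{Proof of Theorem \ref{numbers}}
The first assertion follows from Theorem \ref{main} and Lemma
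\ref{hs}. Now let $k=\C$ and $\alpha\in\omega_{n,r}$.

For $m\geq1$, a nonsingular divisor of bidegree $(m,3)$ in
$\P^1\times\P^2$ has $\chi=m$, and one of bidegree $(m,4)$ in
$\P^1\times\P^3$ has $\chi=2-m$. Both are simply connected by the
Lefschetz theorem. Taking a product with a projective space, we find a
simply connected $n$-fold $Y$ with $\chi(\sO_Y)=\chi(\alpha)$. Blow-ups
preserve the fundamental group, so Theorem \ref{birat} gives the split
representative.

For the stable representative, Section \ref{stable} provides a stable
bundle $E'$ on a blow-up $Y'$ of $Y$. At a point of $Y'$, perform a
local modification with defect $\alpha-[Y',E']$, which exists by
Proposition \ref{local}. The new bundle agrees with $E'$ away from the
point, and so is stable for the pull-back of the polarization. By the
criterion of Section \ref{stable}, it is stable for an ample class.
\qed

\end{document}
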